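\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\bm{\mathbf{m}}
\def\bp{\mathbf{p}}
\def\be{\mathbf{e}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\MM{\mathcal{M}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ve{\varepsilon}
\def\Vol{\mathrm{Vol}}
\def\diam{\mathrm{diam}\,}
\def\rem{\noindent{\bf Remark. }}

\title{The Brownian sphere viewed from a single point:\\ rigidity and an invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an invariance principle for the Brownian sphere. Consider a critical branching random walk conditioned to have $n$ vertices, whose offspring distribution has an exponential moment and whose displacements are centered with a finite moment of order larger than $8$. The planar map obtained from it by the Schaeffer construction converges, after rescaling, to the Brownian sphere. No invariance of the map under re-rooting is required. The proof rests on a rigidity property, which says that distances from one point determine the whole metric. In particular, the length of any curve of the Brownian sphere that is H\"older continuous with exponent larger than $1/2$ is the total variation, along this curve, of the distance from any given point. The exponent $1/2$ cannot be lowered. The same formula holds in the interior of the Brownian disk viewed from a boundary point.
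\end{abstract}

\tableofcontents

\section{Introduction}

The basic spaces of Brownian geometry are built from continuous random trees carrying Brownian labels, and the labels record distances from one distinguished point. This point is a typical point in the case of the Brownian sphere \cite{Uniq,MM,Mie}. In the case of the Brownian disk, it is an interior point in the construction of Bettinelli and Miermont \cite{Bet,BM}, and a boundary point in the construction of Le Gall \cite{View}. In each case, the labels give an upper bound $D^\circ$ for the distance between two arbitrary points, and the metric $D$ is defined as the largest one compatible with this bound. Such a definition does not explain why a discrete model with the correct labels should not contain shorter paths. In the proofs of convergence based on labeled trees, the missing lower bound comes from a symmetry: the distinguished vertex of the discrete model can be replaced by a uniformly chosen vertex. This symmetry is essential in \cite{Uniq,Mie}, and it is an assumption in the universality argument of \cite[Section 8]{Uniq} and in its general form in \cite{ABA}. The purpose of this work is to show that it can be dispensed with, because the view from a single point already determines the metric.

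Let us describe our main application. Take a critical Galton--Watson tree conditioned to have $n$ vertices, and assign labels to its vertices by summing independent centered increments along ancestral lines. For simplicity, suppose here that the increments are integers. Join each corner of the tree to the next corner with a strictly smaller label, by an edge whose length is the difference of the two labels, and join the corners with minimal label to an extra vertex. If the offspring distribution is geometric and the increments are uniform on $\{-1,0,1\}$, this produces a uniform quadrangulation. For other distributions one still gets a planar map in which labels give distances from the extra vertex, but there is no reason for this vertex to look like the other ones. The convergence of the labeled tree to the Brownian snake is classical \cite{JM}. Theorem \ref{invariance} below states that, under moment assumptions, the map itself converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense. The two distributions enter the result only through their variances, as in Donsker's theorem.

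The reason behind this result is a property of the limiting space. Theorem \ref{length} states that almost surely, for every point $x$ of the Brownian sphere and every curve $\gamma$ that is H\"older continuous with exponent $\alpha>1/2$,
\begin{equation}\label{main-formula}
\mathrm{length}(\gamma)=\hbox{total variation of }\ t\mapsto D(x,\gamma(t)).
\end{equation}
Informally, such a curve can only move straight toward $x$ or straight away from $x$. Formula \eqref{main-formula} fails for every $\alpha<1/2$. Indeed, level sets of the distance from a typical point contain boundaries of Brownian disks, and these have the regularity of the five-dimensional Bessel bridge found in \cite{View}. We deduce (Theorem \ref{rigidity}) that $D$ is the only geodesic metric $d$ with the same topology and the same distances from the distinguished point such that $D\leq C\,d^\alpha$ for some $\alpha>1/2$. When $d\leq D$, it suffices that $d$-balls of radius $r$ have volume $O(r^\beta)$ for some $\beta>3$. Formula \eqref{main-formula} also applies in the interior of the Brownian disk, where it expresses lengths in terms of the labels of \cite{View} (Corollary \ref{disk}). All these results follow from Theorem \ref{criterion}, which gives conditions for an arbitrary sequence of graphs to converge to the Brownian sphere.

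There are two main ingredients. The first one, Proposition \ref{strip}, says that a curve along which labels are almost constant has dimension at least $2$, in a quantitative sense and uniformly over all curves. By iterating this estimate, one finds that a curve with Lipschitz labels and H\"older exponent larger than $1/2$ has every H\"older exponent smaller than $1$. The second ingredient, Proposition \ref{almost-lip}, goes from there to the exact Lipschitz constant. A curve that violates the expected bound must resemble, at most scales, a geodesic along which labels vary at a speed smaller than $1$, and we show that this is impossible. To apply these results to branching random walks, we couple the discrete labeled tree with the Brownian snake, with an error on labels smaller than $n^{1/8}$ (Proposition \ref{coupling}).

Our arguments use known properties of the Brownian sphere, so they do not give a new proof of the convergence of uniform quadrangulations. The closest earlier results are the key estimates of Le Gall \cite{Uniq} and Miermont \cite{Mie}, which amount to \eqref{main-formula} when $x$ is typical and $\gamma$ is the geodesic between two other typical points. We combine Miermont's estimate with the strong confluence of geodesics proved by Miller and Qian \cite{MQ}. Independence between scales is obtained through Liouville quantum gravity, following Gwynne and Miller \cite{GMloc,GM}. The idea that a curve of dimension close to $1$ is nearly straight at most scales is familiar from \cite{BJ,EFW}. Curien and Le Gall \cite{CLG} showed that certain local modifications of distances in uniform triangulations only change the limit by a constant factor, and their proof also uses re-rooting. A rigidity property of a different kind, concerning quasisymmetric maps, has been obtained by Miller and Tian \cite{MT}.

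Section \ref{sec:prelim} lists the results that we take from the literature. Section \ref{sec:strip} deals with curves having almost constant labels, and Section \ref{sec:oblique} with curves that are almost Lipschitz. In Section \ref{sec:recover}, we prove the convergence criterion, the length formula and the rigidity theorem. Section \ref{sec:inv} contains the invariance principle.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Brownian sphere}

Let $\be$ be a normalized Brownian excursion, and set $d_\be(s,t):=\be_s+\be_t-2\min_{[s\wedge t,s\vee t]}\be$. We write $\T$ for the $\R$-tree $[0,1]/\{d_\be=0\}$ and $p:[0,1]\to\T$ for the projection. The tree is rooted at $p(0)$. Conditionally on $\be$, the label process $Z$ is the continuous centered Gaussian process such that $Z_0=0$ and $Z_s-Z_t$ has variance $d_\be(s,t)$. We view $[0,1]$ as a circle, and for a continuous function $f$ on this circle we set
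$$D^\circ_f(s,t):=f(s)+f(t)-2\max\Big(\min_{[s,t]}f,\ \min_{[t,s]}f\Big),$$
where $[s,t]$ and $[t,s]$ are the two arcs with endpoints $s$ and $t$. Let $D^\circ:=D^\circ_Z$, and let $D$ be the largest pseudo-metric on $[0,1]$ that is bounded above by $D^\circ$ and vanishes whenever $d_\be$ does. The Brownian sphere is the compact geodesic space $\bm:=[0,1]/\{D=0\}$. We write $\bp:[0,1]\to\bm$ for the projection. Both $\T$ and $\bm$ carry the pushforward of Lebesgue measure, which is denoted by $\Vol$ in the case of $\bm$. Labels make sense on $\T$ and on $\bm$. If $x_*\in\bm$ is the point with minimal label, then $D(x_*,x)=Z_x-\min Z$ for every $x\in\bm$.

The following properties hold almost surely.
\begin{itemize}
\item[(P1)] We have $\bp(s)=\bp(t)$ if and only if $d_\be(s,t)=0$ or $D^\circ(s,t)=0$ \cite{Topo,LGP}.
\item[(P2)] The minimal label on any curve from $\bp(s)$ to $\bp(t)$ is at most the minimal label on the segment of $\T$ from $p(s)$ to $p(t)$ \cite[Proposition 3.1]{Geo}.
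\item[(P3)] For every small $\delta>0$, $\be$ is $(\frac12-\delta)$-H\"older, and $Z$ (hence $\bp$) is $(\frac14-\delta)$-H\"older. For $r\leq1$, all balls of radius $r$ in $\bm$ have volume between $c\,r^{4+\delta}$ and $C\,r^{4-\delta}$ \cite[Corollary 6.2]{Geo}, and all balls of radius $r$ in $\T$ have volume at most $C'r^{2-\delta}$ \cite{Cro}. The random constant $C$ and the H\"older constant of $Z$ have moments of all orders.
\end{itemize}
As a consequence, for every $\delta>0$ there is a random constant $C_\delta$ such that
\begin{equation}\label{tree-holder}
D(s,t)\leq C_\delta\,d_\be(s,t)^{1/2-\delta}.
\end{equation}
To see this, set $r=d_\be(s,t)$ and cut $[0,1]$ into intervals of length about $r^2$. By (P3), the segment from $p(s)$ to $p(t)$ meets the images of $r^{-o(1)}$ of these intervals, and each of them has $D$-diameter at most $r^{1/2-o(1)}$.

We will also use the Brownian snake excursion measure $\N_0$, under which $\be$ is replaced by an excursion distributed according to the It\^o measure, with duration $\sigma$. Conditionally on $\sigma$, one gets a scaled copy of the preceding objects.
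\begin{itemize}
\item[(P4)] For fixed $t\in[0,1]$, the law of the labeled tree is unchanged when it is re-rooted at $p(t)$, times are shifted cyclically by $t$, and $Z_t$ is subtracted from all labels \cite{LGW,MM}.
\item[(P5)] Argue under $\N_0$ and let $a<0$. The {\it excursion intervals} at level $a$ are the connected components of the set of all $s$ such that a strict ancestor of $p(s)$ has label $a$. Say that such an interval is {\it $h$-deep} if the minimum of $Z$ over it is at most $a-h$. Let $0<h\leq H$. Given the number of $h$-deep intervals, these intervals, listed chronologically, are $H$-deep independently with probability $(h/H)^2$.
\end{itemize}
Property (P5) follows from the special Markov property, in the form given in the appendix of \cite{Sub}, and from the formula $\N_0(\min Z\leq-h)=3/(2h^2)$.

\subsection{Geodesics}

Geodesics are parametrized at unit speed. Let $\X$ be the dense subset of $\bm$ formed by a sequence of independent points with law $\Vol$. The law of the pointed measure metric space $(\bm,D,\Vol,x_*)$ is unchanged if $x_*$ is replaced by one of these points \cite{Geo,Stars}. The following properties hold almost surely.
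\begin{itemize}
\item[(G1)] Any two points are joined by finitely many geodesics \cite[Theorem 1.6]{MQ}.
\item[(G2)] Let $\xi:[0,T]\to\bm$ be a geodesic and $0<s<t<T$. Then $\xi([s,t])$ is contained in every geodesic whose range is close enough to that of $\xi$ in the Hausdorff distance \cite[Theorem 1.1]{MQ}. It is also contained in a geodesic between two points of $\X$ \cite[Theorem 1.7]{MQ}.
\item[(G3)] If $\xi$ is a geodesic between two points of $\X$, and $z\in\X$, the derivative of $t\mapsto D(z,\xi(t))$ is equal to $\pm1$ almost everywhere.
\item[(G4)] For almost every $s$, there is a unique geodesic from $\bp(s)$ to $x_*$. For two such times $s,t$, these geodesics meet at a point $y$ such that $(Z_s-Z_y)+(Z_t-Z_y)\leq D^\circ(s,t)$ \cite{Geo}.
\end{itemize}
Property (G3) is trivial if $z$ is an endpoint of $\xi$. Otherwise, by \cite[Proposition 8]{Mie}, for almost every $t$ some geodesic from $\xi(t)$ to $z$ contains another point $\xi(t')$, and then $D(z,\xi(\cdot))$ has slope $\pm1$ between $t$ and $t'$.

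\subsection{The conformal structure}
\label{sec:LQG}

The facts in this subsection are only used in the proof of Proposition \ref{scales}. Let $\Phi$ be a whole-plane Gaussian free field, and let $D_\Phi$ be the associated $\sqrt{8/3}$-Liouville quantum gravity metric.
\begin{itemize}
\item[(L1)] $D_\Phi$ is a length metric on $\CC$, and the intrinsic metric that it induces on an open set is a function of the restriction of $\Phi$ to this set. Adding a constant to $\Phi$ multiplies $D_\Phi$ by a constant. Modulo multiplicative constants, the law of $D_\Phi$ is invariant under translations and dilations \cite{GM}. There are deterministic exponents $0<\chi<1<\chi'$ such that a.s., on every compact set, $|z-w|^{\chi'}\leq D_\Phi(z,w)\leq|z-w|^\chi$ when $|z-w|$ is small \cite{DFGPS}.
\item[(L2)] There is a deterministic function $g$, locally Lipschitz on $\CC\setminus\{0\}$, such that a scale invariant property of metric spaces holds a.s.\ for $(\bm,D)$ if and only if it holds a.s.\ for $(\CC\cup\{\infty\},D_{\Phi+g})$. This combines the identification of the Brownian sphere with the quantum sphere \cite{MS,GM} and the description of the latter by the Liouville field \cite{AHS}. By the Cameron--Martin theorem, the restrictions of $\Phi$ and $\Phi+g$ to a relatively compact open subset of $\CC\setminus\{0\}$, viewed modulo additive constants, have equivalent laws.
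\item[(L3)] Let $M>2$, $a>0$ and $u\in(0,1)$. There are constants $q<1$ and $C$ with the following property. Let $z\in\CC$, and for $k\geq1$ let $E_k$ be an event of probability at least $q$, determined by the restriction of $\Phi$, modulo additive constants, to $\{w:4M^{-k-1}<|w-z|<2M^{-k}\}$. Then the probability that fewer than $(1-u)n$ of the events $E_1,\ldots,E_n$ occur is at most $Ce^{-an}$ \cite[Lemma 3.1]{GMloc}.
\end{itemize}

\section{Curves with almost constant labels}
\label{sec:strip}

This section is devoted to the following estimate.

\begin{proposition}\label{strip}
Let $\delta>0$. Almost surely, for every sufficiently small $\ve>0$ and every $r>0$, any curve of $\bm$ with diameter $r$, along which the oscillation of $Z$ is at most $\ve$, contains at least $\ve^\delta(r/\ve)^2$ points at mutual distances at least $\ve$.
\end{proposition}

Since $\delta$ is arbitrary, this statement is not affected when distances are multiplied by a constant. So, in this section, we argue under the probability measure $\N_0(\cdot\mid1\leq\sigma\leq2)$. We rescale time linearly so that it still runs over $[0,1]$, and we keep the same notation.

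We fix a small $\kappa>0$. The parameters $\ve$ and $h$ are negative powers of $2$, and $K$ is the power of $2$ such that $\ve^{-\kappa}\leq K<2\ve^{-\kappa}$. We always assume that
$$K^{28}\ve\leq h\leq1.$$
We write $X\lesssim Y$ if, for every $\delta>0$, a.s.\ for $\ve$ small enough, the bound $X\leq\ve^{-\delta}Y$ holds uniformly in $h$ and in all other objects under consideration.

A {\it cell} is an interval $[kh^4,(k+1)h^4]$ with $0\leq k<h^{-4}$. We say that a subset of $\bm$, or of $\T$, meets a cell if it meets its image under $\bp$, or under $p$. Comparing volumes, we get from (P3):
\begin{itemize}
\item[(a)] the image of a cell in $\bm$ has diameter $\lesssim h$;
\item[(b)] a subset of $\bm$ with diameter at most $r$, where $r\geq h$, meets $\lesssim(r/h)^4$ cells;
\item[(c)] a ball of radius $5h^2$ in $\T$ meets $\lesssim1$ cells.
\end{itemize}
For fixed $\delta$, the bounds (a) and (b) fail with probability $O(\ve^k)$ for every $k$.

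For a continuous function $f$ on the circle and $\rho\geq0$, let $G(f,\rho)$ be the graph on cells in which two cells are adjacent if they contain respective times $s,t$ such that $d_\be(s,t)=0$ or $D^\circ_f(s,t)\leq\rho$. Note that
\begin{equation}\label{perturb}
G(f,\rho)\subset G(f',\rho+4\|f-f'\|_\infty).
\end{equation}
A {\it grid time} is a multiple $t$ of $h^4/K$ such that $p(t)$ has height at least $2h^2$. For a grid time $t$, we let $J_t$, resp.\ $I_t$, be the segment of ancestors of $p(t)$ whose distance from $p(t)$ lies in $[h^2/4,h^2]$, resp.\ in $[h^2,2h^2]$. We write $m_t$ for the minimal label on $J_t$. Our first lemma shows that many of these minima cannot be almost equal in a small region.

\begin{lemma}\label{few-minima}
Fix an integer $M\geq1+7/\kappa$. Almost surely, for $\ve$ small enough and for every $h$, there are no grid times $t_1,\ldots,t_M$ such that, for all $i\neq j$:
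\begin{itemize}
\item[\rm(i)] $d_\be(t_i,t_j)>4h^2$;
\item[\rm(ii)] $|m_{t_i}-m_{t_j}|\leq4\ve$;
\item[\rm(iii)] $t_i$ and $t_j$ belong to cells at distance at most $K^5$ in $G(Z,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition on $\be$, and fix grid times that satisfy (i), listed so that the heights of the points $p(t_i)$ are nondecreasing. The segments $I_{t_i}$ are disjoint. Let $h\xi_i$ be the increment of $Z$ along $I_{t_i}$, and for $u\in\T$ let $h^2\varphi_i(u)$ be the length of the intersection of $I_{t_i}$ with the ancestral line of $u$. Then
$$Z=Z'+h\sum_{i=1}^M\xi_i\varphi_i,$$
where the $\xi_i$ are independent standard Gaussian variables, which are independent of $Z'$. We have $\varphi_i=1$ on $J_{t_i}$. If $j>i$, we have $\varphi_j=0$ on $J_{t_i}$, since otherwise $I_{t_j}$ would contain an ancestor of $p(t_i)$, and this would give $d_\be(t_i,t_j)\leq4h^2$. Hence $m_{t_i}-h\xi_i$ is a function of $(Z',\xi_1,\ldots,\xi_{i-1})$. It follows that the conditional probability of (ii) given $Z'$ is at most $(4\ve/h)^{M-1}$.

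Write $A(f,\rho)$ for the event in (iii), with $G(Z,0)$ replaced by $G(f,\rho)$, and let $F$ be the event $\{4\sum_i|\xi_i|\leq K\}$. By \eqref{perturb}, on $F$, the event $A(Z,0)$ implies $A(Z',Kh)$, and the latter implies $A(Z,2Kh)$. Since $F$ is independent of $Z'$ and has probability at least $1/2$ for $\ve$ small, we get
\begin{align*}
\P(\hbox{(ii) and (iii)}\mid\be)&\leq\P(F^c)+(4\ve/h)^{M-1}\,\P(A(Z',Kh)\mid\be)\\
&\leq\P(F^c)+2\,(4\ve/h)^{M-1}\,\P(A(Z,2Kh)\mid\be).
\end{align*}
We now sum over $t_1,\ldots,t_M$ and take expectations. There are at most $\ve^{-5}$ grid times, and $\P(F^c)=O(\ve^k)$ for every $k$. By (a), a ball of radius $K^5$ in $G(Z,2Kh)$ has an image in $\bm$ of diameter $\lesssim K^6h$. By (b), outside an event of probability $O(\ve^k)$ for every $k$, each such ball contains at most $K^{26}$ grid times. So the probability that there exist grid times satisfying (i)--(iii) is at most
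$$O(\ve^2)+O(1)\,\ve^{-5}\,(4K^{26}\ve/h)^{M-1}=O(\ve^2).$$
We conclude by summing over $h$ and $\ve$ and using the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{two-scales}
Any curve of diameter $Kh$ along which the oscillation of $Z$ is at most $\ve$ contains $\gtrsim K^2$ points at mutual distances at least $4h$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $t_0\in[0,1]$ be a multiple of $\ve^5$. Set $a:=Z_{t_0}-2\ve$, and let $\mathcal C$ be the connected component of $\{u\in\T:Z_u>a\}$ that contains $p(t_0)$. Say that a time $t$ is {\it low} if $p(t)$ belongs to the closure of $\mathcal C$ and $Z_t\leq a+4\ve$, and that a cell is low if it contains a low time. We claim that the following holds uniformly in $t_0$.
\begin{itemize}
\item[$(*)$] Consider an arc that is a union of cells, $k\geq1$ of which are low. Then the images in $\bm$ of its low times are covered by $\lesssim1$ sets of diameter $\lesssim h\sqrt k$.
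\end{itemize}

Re-root the tree at $p(t_0)$ and consider the excursion intervals at level $a$. Their endpoints are low times, they contain no low time, and $Z\geq a$ outside of them. By (P3), an $h$-deep interval has length $\gtrsim h^4$. So there are at most $\ve^{-5}$ such intervals, and each cell contains $\lesssim1$ of their endpoints. Fix $\delta>0$ and a power of two $H\in[h,2/h]$. By (P5) and the Chernoff bound, the $\N_0$-measure of the event that, for some $j$, among the first $\ve^{-5}$ $h$-deep intervals one finds $j$ consecutive ones including more than $\ve^{-\delta}(1+jh^2/H^2)$ $H$-deep intervals, is $O(\ve^k)$ for every $k$. By (P4) this applies to each $t_0$. Using the Borel--Cantelli lemma, we get that any $j$ cyclically consecutive $h$-deep intervals include $\lesssim1+jh^2/H^2$ $H$-deep intervals, uniformly in $t_0$, $j$ and $H$.

An excursion interval that meets the arc in $(*)$ has an endpoint in one of its low cells. So this arc meets $\lesssim k$ $h$-deep intervals. If $h\sqrt k\leq H<2h\sqrt k$, it therefore meets $\lesssim1$ $H$-deep intervals. Removing them leaves $\lesssim1$ subarcs on which $Z\geq a-H$. Two low times $s,t$ of the same subarc satisfy $D^\circ(s,t)\leq2(H+4\ve)$, and $(*)$ follows. From now on, $\T$ is again rooted at $p(0)$.

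\smallskip
{\it Step 2.} Let $\gamma$ be a curve as in the lemma. A time $s$ is {\it visited} if $\bp(s)$ lies on $\gamma$, and a cell is visited if it contains a visited time. Let $N$ be the number of visited cells. By (b), $N\lesssim K^4$. Say that two cells are {\it linked} if they contain respective visited times $s,t$ with $\bp(s)=\bp(t)$. Since $\gamma$ is connected and images of cells are closed, any two visited cells are joined by a chain of at most $N$ links. By (P1), linked cells are adjacent in $G(Z,0)$.

Choose $t_0$ within distance $\ve^5$ of a visited time $s_0$. The oscillation of $Z$ between $t_0$ and $s_0$ is less than $\ve/2$. So $p(s_0)\in\mathcal C$, and labels on $\gamma$ belong to $(a,a+4\ve)$. By (P2), $p(s)\in\mathcal C$ for every visited time $s$. In particular, visited times are low.

Call a visited time $s$ a {\it gate} if $p(s)$ has a descendant in $\mathcal C$ at distance $h^2$. We claim that $\lesssim1$ cells contain a gate. By (c), we may disregard gates $s$ such that $p(s)$ is within distance $2h^2$ of the point of minimal height in the closure of $\mathcal C$. Let $s$ be any other gate, and let $v\in\mathcal C$ be a descendant of $p(s)$ at distance $h^2/2$. By (P3), there is a multiple $t$ of $h^4/K$ such that $p(t)$ is within distance $h^2/8$ of $v$. Then $t$ is a grid time, and
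$$p(s)\in J_t\subset\mathcal C,$$
because $J_t$ consists of ancestors of $v$ within distance $h^2$ of $p(s)$. Hence $m_t\in(a,a+4\ve)$. Moreover, by applying (c) to the segment from $p(s)$ to $p(t)$, we see that the cells of $s$ and $t$ are at distance $\lesssim1$ in $G(Z,0)$. So any two grid times obtained in this way satisfy (ii) and (iii) in Lemma \ref{few-minima}. A maximal family of them satisfying (i) has fewer than $M$ elements, and the points $p(s)$ under consideration are covered by $M$ balls of radius $5h^2$ in $\T$. Our claim now follows from (c).

\smallskip
{\it Step 3.} Consider a link given by times $s\leq t$ which are not gates. We verify that one of the two arcs between $s$ and $t$ meets $\lesssim1$ low cells. If $D^\circ(s,t)=0$, then $Z\geq Z_s$ on one of these arcs. Any low time $r$ of this arc satisfies $D^\circ(r,s)\leq4\ve$, and we use (b). Otherwise $p(s)=p(t)$. Then, for any low time $r\in[s,t]$, the point $p(r)$ is a descendant of $p(s)$ in the closure of $\mathcal C$. It is within distance $h^2$ of $p(s)$ since $s$ is not a gate, and we use (c).

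Every visited cell is joined by at most $N$ links of this type to a cell containing $s_0$ or a gate. By Step 2, visited cells are thus contained in $\lesssim1$ arcs, each of which contains $\lesssim N$ low cells. By $(*)$, $\gamma$ is covered by $\lesssim1$ sets of diameter $\lesssim h\sqrt N$. Since $\gamma$ is connected, $Kh\lesssim h\sqrt N$, that is, $N\gtrsim K^2$. Finally, by (b), a maximal subset of $\gamma$ with mutual distances at least $4h$ has $\gtrsim N$ points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
We may assume that $\ve$ is a power of $2$. Let $r_0$ be the largest power of $2$ not exceeding $r\wedge1$, and set $r_j:=K^{-j}r_0$. Suppose that $r_{j+1}\geq K^{28}\ve$. By Lemma \ref{two-scales}, any subcurve of diameter $r_j$ contains $\gtrsim K^2$ subcurves of diameter $r_{j+1}$ at mutual distances at least $2r_{j+1}$. We iterate this until $r_j<K^{29}\ve$, which takes at most $1/\kappa$ steps. We obtain $\gtrsim K^{2j}\gtrsim K^{-58}(r/\ve)^2$ points at mutual distances at least $\ve$. It remains to choose $\kappa<\delta/60$.
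\end{proof}

\section{Curves that are almost Lipschitz}
\label{sec:oblique}

Our goal is now Proposition \ref{almost-lip}. We start by extending (G3) to all geodesics, and to a class of functions that can be defined locally.

\begin{definition}
A function $f$ on an open subset $U$ of $\bm$ is distance-like if it is locally $1$-Lipschitz and if every point of $U$ is the starting point of a nontrivial geodesic in $U$ along which $f$ decreases at unit speed.
\end{definition}

For instance, for every $x\in\bm$, the function $D(x,\cdot)$ is distance-like on $\bm\setminus\{x\}$.

\begin{lemma}\label{cover}
Almost surely, the following holds for every distance-like function $f$ on an open set $U$. The set $U$ is a countable union of relatively closed sets, on each of which $f-D(z,\cdot)$ is constant for some $z\in\X$. Moreover, for every geodesic $\xi$ in $U$, we have $|(f\circ\xi)'|=1$ almost everywhere.
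\end{lemma}

\begin{proof}
Choose a countable dense subset in each of the geodesics between two points of $\X$, and let $\mathcal Y$ be the union of these subsets. Let $x\in U$, and let $\zeta:[0,T]\to U$ be a geodesic from $x$ along which $f$ decreases at unit speed.

For $s$ small enough, the restriction of $\zeta$ to $[0,s]$ is the only geodesic from $x$ to $\zeta(s)$. Otherwise, for arbitrarily small $s$, we would get a geodesic from $x$ to $\zeta(T)$ that differs from $\zeta$ but agrees with it on $[s,T]$, and this would contradict (G1). Fix such an $s$, and let $z\in\X$ tend to $\zeta(s)$. By compactness, geodesics from $x$ to $z$ converge to $\zeta([0,s])$. By (G2), we can thus choose $z$ so that a geodesic from $x$ to $z$ contains $\zeta([s/3,2s/3])$. By (G2) again, this segment contains a point $y\in\mathcal Y$. Then
$$f(x)=f(y)+D(x,y)=D(z,x)+\big(f(y)-D(z,y)\big).$$
There are countably many pairs $(y,z)$, and the first assertion follows.

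By (G2) and (G3), $D(z,\xi(\cdot))$ has derivative $\pm1$ a.e., for every geodesic $\xi$ and every $z\in\X$. Two Lipschitz functions whose difference is constant on a set have the same derivative a.e.\ on this set, which gives the second assertion.
\end{proof}

Let $\theta,\delta\in(0,1)$. We say that $x\in\bm$ is {\it $(\theta,\delta)$-oblique at scale $R$} if there is a $1$-Lipschitz path $c:[0,R]\to\bm$ such that
$$D(x,c(0))\leq\delta R,\qquad D(c(0),c(R))\geq(1-\delta)R,\qquad|Z_{c(s)}-Z_{c(t)}|\leq\theta|s-t|+\delta R\quad\hbox{for all }s,t.$$
Sets of scales will be measured with the logarithmic measure $\mathrm dR/R$.

\begin{proposition}\label{scales}
For every $\theta\in(0,1)$, there are constants $\delta,c_0>0$ such that the following holds almost surely. For every $x$ outside a subset of $\bm$ of Hausdorff dimension at most $1/2$, and for every $r$ small enough (depending on $x$), the scales in $[r,1]$ at which $x$ is not $(\theta,\delta)$-oblique have logarithmic measure at least $c_0\log(1/r)$.
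\end{proposition}

\begin{proof}
By (L2), it suffices to prove the statement for the metric $D_{\Phi+g}$, simultaneously for all choices of the point $x_*$, with $Z$ replaced by the distance from $x_*$. In this proof, $D$ stands for $D_\Phi$ or $D_{\Phi+g}$.

\smallskip
{\it Step 1.} For a closed square $Q$ with sides parallel to the axes, let $Q^+$ be the open concentric square that is three times larger, and set $L=L(Q):=D(Q,\partial Q^+)/10$. A {\it $\delta$-configuration} for $Q$ consists of a $1$-Lipschitz path $c$ indexed by $[0,L]$ and of a $1$-Lipschitz function $f$ on the closed ball of radius $4L$ centered at $c(0)$, such that:
\begin{itemize}
\item $D(c(0),Q)\leq\delta L$ and $D(c(0),c(L))\geq(1-\delta)L$;
\item $|f(c(s))-f(c(t))|\leq\theta|s-t|+\delta L$ for all $s,t$;
\item if $D(c(0),y)\leq3L$, there exists $y'$ such that $D(y,y')=f(y)-f(y')=L$.
\end{itemize}
We say that $Q$ is {\it good} if it has no $\delta$-configuration, and if $L(Q')\leq L(Q)/2$ for every square $Q'\subset Q$ whose side is at most $\delta$ times that of $Q$. Otherwise $Q$ is {\it bad}. Geodesics between points of the above ball stay within distance $9L$ of $Q$. So, by (L1), the event that $Q$ is good only depends on the restriction of the field to $Q^+$, modulo additive constants. This event increases as $\delta$ decreases. For the field $\Phi$, its probability does not depend on $Q$.

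This probability tends to $1$ as $\delta\to0$. By (L2), it is en¶ough to consider $\Phi+g$ and a square far from $0$. The condition on subsquares holds for small $\delta$ by continuity. Suppose that $Q$ has $\delta$-configurations for arbitrarily small $\delta$. Extend the functions $f$ to $1$-Lipschitz functions on the whole space, normalize them by $f(c(0))=0$, and extract a limit. We obtain a geodesic $c$ and a function $f$ which is distance-like on the open ball of radius $3L$ centered at $c(0)$, such that $f\circ c$ is $\theta$-Lipschitz. This is excluded by Lemma \ref{cover}.

\smallskip
{\it Step 2.} Set $u:=\chi/16$, and fix an integer $M$ such that $M^{\chi/8}\geq1000$. We consider $M$-adic squares, those of generation $k$ having side $M^{-k}$. We let $Q_k(z)$ be the square of generation $k$ that contains $z$, with a fixed convention on boundaries. Say that a square is {\it clean} if at most $500$ of its $M^2$ children are bad.

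We first argue with the field $\Phi$. Let $E_k(z)$ be the event that all children of $Q_k(z)$ at Euclidean distance at least $10M^{-k-1}$ from $z$ are good. On this event, $Q_k(z)$ is clean. By Step 1, we can fix $\delta$ so that (L3) applies to the events $E_k(z)$ with $a=3\log M$. Take a union bound over the centers $z$ of the $M^{2n}$ squares of generation $n$ in a given unit square. We get that a.s., for $n$ large, each of these squares has at most $un+1$ ancestors of generations $0,\ldots,n-1$ that are not clean.

Suppose that a line of descent $Q_0\supset Q_1\supset\cdots\supset Q_n$ contains fewer than $un$ good squares. Then all its steps, except at most $2un+1$ of them, go from a clean square to a bad child. For a given $Q_0$, the number of such lines is therefore at most
$$2^n\,500^n\,M^{4un+2}\leq M^{2+3\chi n/8}.$$
Let $\mathcal E$ be the set of all $z\neq0$ such that $\{k:Q_k(z)\hbox{ is good}\}$ has lower density smaller than $u$. We have shown that the Euclidean Hausdorff dimension of $\mathcal E$ is at most $\chi/2$. By (L1), its dimension for $D$ is at most $1/2$. This is a local property, so by (L2) it also holds for $\Phi+g$, as do the H\"older bounds in (L1) up to constants.

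\smallskip
{\it Step 3.} Let $x\notin\mathcal E\cup\{0,\infty,x_*\}$, and let $Q$ be a sufficiently small good square containing $x$. Then $x$ is not $(\theta,\delta/2)$-oblique at any scale $R\in[L(Q),2L(Q)]$. Indeed, by restricting the path to $[0,L(Q)]$ and taking $f=D(x_*,\cdot)$, we would get a $\delta$-configuration. Fix an integer $m$ such that $M^{-m}\leq\delta$. Good squares $Q_k(x)$ whose generations differ by at least $m$ give intervals $[L,2L]$ with disjoint interiors. For $n$ large, the squares of generation at most $n$ thus provide at least $un/(2m)$ such intervals, and they are contained in $[M^{-2\chi'n},1]$. The proposition follows, with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{proposition}\label{almost-lip}
Almost surely, the following holds. Let $\gamma:[0,T]\to\bm$ be a curve such that, for every $\beta\in(0,1)$, there is a constant $C_\beta$ with
$$|Z_{\gamma(s)}-Z_{\gamma(t)}|\leq|s-t|\leq D(\gamma(s),\gamma(t))\leq C_\beta|s-t|^\beta\quad\hbox{for all }s,t.$$
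Then $D(\gamma(s),\gamma(t))=|s-t|$ for all $s,t$.
\end{proposition}

\begin{proof}
Fix a realization of $\bm$ such that Proposition \ref{scales} holds for every rational $\theta$. For an interval $I$ of length $|I|$, set $\phi(I):=\diam\gamma(I)$ and $\rho(I):=\phi(I)/|I|\geq1$. We argue by contradiction, assuming that $\rho(I_0)>1$ for some interval $I_0$. Choose a rational $\theta\in(1/\rho(I_0),1)$, let $\delta$ and $c_0$ be given by Proposition \ref{scales}, and fix an integer $A>8/\delta$ so large that
\begin{equation}\label{choiceA}
\log(A\delta/8)>(1-c_0)\log A.
\end{equation}

The children of an interval $I$ are the $A$ subintervals obtained by cutting it into equal parts. Let $S(I)\geq\phi(I)$ be the sum of the values of $\phi$ on the children of $I$. We define an auxiliary Markov chain $I_0\supset I_1\supset\cdots$, which moves from $I$ to a child $I'$ with probability $q(I'):=\phi(I')/S(I)$. In this proof, probabilities refer to this chain. Let $\tau$ be the point common to all $I_k$, and set $x:=\gamma(\tau)$. We make three observations.

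First, $\P(I_n=I)\leq\phi(I)/\phi(I_0)\leq C_\beta|I|^\beta/\phi(I_0)$ for every $\beta<1$. So the law of $\tau$ does not charge sets of dimension smaller than $1$. Since $\gamma^{-1}$ is Lipschitz, $x$ is a.s.\ outside the exceptional set of Proposition \ref{scales}.

Second, $\E[1/\rho(I_{k+1})\mid I_k]=|I_k|/S(I_k)\leq1/\rho(I_k)$. By the maximal inequality for nonnegative supermartingales, the event that $\rho(I_k)\geq1/\theta$ for all $k$ has positive probability.

Third, we have
$$\E\Big[\log\frac{\rho(I_{k+1})}{\rho(I_k)}\ \Big|\ I_k=I\Big]=\log\frac{S(I)}{\phi(I)}+\sum_{I'}q(I')\log(Aq(I')),$$
and both terms on the right are nonnegative. Let $\lambda(I)$ be the maximum of $\phi$ over the children of $I$, and say that $I$ is {\it regular} if $\lambda(I)\leq\phi(I)/(A-1)$. If the right-hand side is small, then $S(I)/\phi(I)$ is close to $1$ and all $q(I')$ are close to $1/A$, so that $I$ is regular. Hence the right-hand side is bounded below by a positive constant depending only on $A$ when $I$ is not regular. On the other hand, $\E[\log\rho(I_n)]=o(n)$ by our assumption on $\gamma$. It follows that the proportion of regular intervals among $I_0,\ldots,I_{n-1}$ tends to $1$ in probability, and a.s.\ along a subsequence.

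Fix a trajectory of the chain with these three properties. Suppose that $I_k$ is regular, set $\lambda:=\lambda(I_k)$, and let $y_0,\ldots,y_A$ be the images under $\gamma$ of the successive endpoints of its children. Then
$$D(y_{i-1},y_i)\leq\lambda,\qquad|Z_{y_i}-Z_{y_{i-1}}|\leq|I_k|/A\leq\theta\,\phi(I_k)/A\leq\theta\lambda.$$
Two times that realize the diameter $\phi(I_k)\geq(A-1)\lambda$ must span at least $A-1$ children, so $D(y_0,y_A)\geq(A-4)\lambda$. Let $c:[0,A\lambda]\to\bm$ be a $1$-Lipschitz path with $c(i\lambda)=y_i$ for all $i$. Then, for all $s,t$,
$$D(c(s),c(t))\geq|s-t|-4\lambda,\qquad|Z_{c(s)}-Z_{c(t)}|\leq\theta|s-t|+2\lambda.$$
The point $x$ is within distance $\lambda$ of some $y_i$, and from $y_i$ we can follow $c$ in one of the two directions for a time $A\lambda/2$. So $x$ is $(\theta,\delta)$-oblique at all scales in $[4\lambda/\delta,A\lambda/2]$.

This interval has logarithmic measure $\log(A\delta/8)$ and is contained in $[\phi(I_{k+1}),\phi(I_k)]$. The sequence $\phi(I_k)$ is nonincreasing, and $\phi(I_n)\geq|I_n|=A^{-n}|I_0|$. Along our subsequence, oblique scales in $[|I_n|,1]$ therefore have logarithmic measure at least $(n-o(n))\log(A\delta/8)$, whereas $\log(1/|I_n|)\sim n\log A$. By \eqref{choiceA}, this contradicts Proposition \ref{scales}.
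\end{proof}

\section{Recovering the metric from the labels}
\label{sec:recover}

We now combine Propositions \ref{strip} and \ref{almost-lip}. In the next statement, graphs may be infinite, and they may depend on $\bm$ in an arbitrary way. Condition (i) allows an edge to be much shorter than the distance in $\bm$ between its endpoints.

\begin{theorem}\label{criterion}
Almost surely, the following holds for every $b\in(1,2)$ and every sequence of positive numbers $\eta_n\to0$. For every $n$, let $G_n$ be a connected graph with positive edge lengths, let $d_n$ be the associated distance on its vertex set $V_n$, and let $\Psi_n:V_n\to\bm$. Assume that:
\begin{itemize}
\item[\rm(i)] every edge $\{u,v\}$ has length at least $\eta_n^b$ and satisfies $D(\Psi_n(u),\Psi_n(v))\leq\eta_n$;
\item[\rm(ii)] $|Z_{\Psi_n(u)}-Z_{\Psi_n(v)}|\leq d_n(u,v)+\eta_n$ for all $u,v\in V_n$;
\item[\rm(iii)] $d_n(u,v)\leq D(\Psi_n(u),\Psi_n(v))+o(1)$ uniformly in $u,v$, and $\sup_{x\in\bm}D(x,\Psi_n(V_n))\to0$.
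\end{itemize}
Then
$$\lim_{n\to\infty}\ \sup_{u,v\in V_n}\big|d_n(u,v)-D(\Psi_n(u),\Psi_n(v))\big|=0.$$
\end{theorem}

\begin{proof}
By (iii) and the Arzel\`a--Ascoli argument, every subsequence has a further subsequence along which $d_n(u,v)-d(\Psi_n(u),\Psi_n(v))$ tends to $0$ uniformly, for some pseudo-metric $d\leq D$ on $\bm$. We argue along such a subsequence, and we have to prove that $d=D$. By (ii), $d(x,y)\geq|Z_x-Z_y|$. By (i) and (iii), all edges of an almost shortest path in $G_n$ are short, so $d$ has midpoints.

Fix $b'\in(b,2)$ and $\beta\in(b/b',1)$. We claim that, for $\tau>0$ small enough,
\begin{equation}\label{bootstrap}
d(x,y)<\tau\quad\hbox{implies}\quad D(x,y)\leq\tau^\beta.
\end{equation}
Suppose that $d(x,y)<\tau$ and $D(x,y)>H:=\tau^\beta$. For $n$ large, there is a path of length less than $\tau$ in $G_n$ between two vertices whose images are at distance greater than $H$. Join the images of its consecutive vertices by geodesics of $\bm$, and run through each of these geodesics in a time equal to the length of the corresponding edge. We get a curve $\gamma$ with diameter at least $H$ and duration at most $\tau$. By (i) and (ii), for every time interval $J$,
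\begin{itemize}
\item the oscillation of $Z$ on $\gamma(J)$ is at most $|J|+3\eta_n$;
\item $\diam\gamma(J)\leq2\eta_n$ if $|J|\leq\eta_n^b$.
\end{itemize}
Set $\ve_0:=H$ and $\ve_{k+1}:=\ve_k^{1/\beta}$. We show by induction that, as long as $\ve_k>3\eta_n$, there is an interval $J_k$ such that
$$\diam\gamma(J_k)\geq\ve_k\quad\hbox{and}\quad|J_k|\leq\tau\,(\ve_k/H)^{b'}.$$
This is clear for $k=0$. Assume that $J_k$ exists and that $\ve_{k+1}>3\eta_n$. Since $b'>1/\beta$, we have $|J_k|\leq\ve_{k+1}$, so the oscillation of $Z$ on $\gamma(J_k)$ is at most $2\ve_{k+1}$. Apply Proposition \ref{strip} with $\delta=(2-b')(1-\beta)/2$, and note that $\ve_k/\ve_{k+1}=\ve_{k+1}^{\beta-1}$. Provided that $\tau$ is small enough, independently of $x,y,n$ and $k$, the curve $\gamma(J_k)$ contains at least $1+(\ve_k/\ve_{k+1})^{b'}$ points at mutual distances at least $2\ve_{k+1}$. Two of them are visited at times that differ by at most $|J_k|(\ve_{k+1}/\ve_k)^{b'}$, and this gives $J_{k+1}$.

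For the last index $k$ such that $\ve_k>3\eta_n$, we have $\ve_k\leq(3\eta_n)^\beta$. So $|J_k|\leq\tau H^{-b'}(3\eta_n)^{\beta b'}\leq\eta_n^b$ if $n$ is large. This contradicts the bound $\diam\gamma(J_k)>2\eta_n$, and \eqref{bootstrap} is proved.

It follows that $D\leq C_\beta\,d^\beta$ for every $\beta\in(0,1)$. In particular $d$ is a metric, and $(\bm,d)$ is a compact geodesic space. Every $d$-geodesic satisfies the assumptions of Proposition \ref{almost-lip}, and we conclude that $d=D$.
\end{proof}

\begin{theorem}\label{length}
Almost surely, for every curve $\gamma$ in $\bm$ which is H\"older continuous with exponent $\alpha>1/2$, and for every $x\in\bm$, the length of $\gamma$ is equal to the total variation of $t\mapsto D(x,\gamma(t))$. It is also equal to the total variation of $f\circ\gamma$, for every function $f$ that is distance-like on an open set containing $\gamma$.
\end{theorem}

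Both sides of the equality may be infinite. The theorem covers all rectifiable curves, since they can be parametrized by length.

\begin{proof}
The total variation is clearly at most the length. For the converse, we first take $x=x_*$. We may assume that $\alpha<1$. Let $b\in(1/\alpha,2)$ and $\eta_n:=1/n$. Define a graph $G_n$ with vertex set $\bm$ by joining $y$ and $y'$ with an edge of length $|Z_y-Z_{y'}|+\eta_n^b$ whenever $D(y,y')\leq\eta_n$. Subdividing geodesics shows that $d_n\leq D+O(\eta_n^{b-1})$. So Theorem \ref{criterion} applies, with $\Psi_n$ the identity, and $d_n\to D$. For $s<t$, the curve $\gamma$ provides a path of $G_n$ from $\gamma(s)$ to $\gamma(t)$ with $O(\eta_n^{-1/\alpha})$ edges. Letting $n\to\infty$, we get that $D(\gamma(s),\gamma(t))$ is at most the variation of $Z\circ\gamma$ on $[s,t]$. This proves the result for $x=x_*$, and therefore also for every $x\in\X$.

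Next let $f$ be distance-like, or let $f=D(x,\cdot)$ with $x$ arbitrary. By Lemma \ref{cover}, the range of $\gamma$ is covered by countably many closed sets on which $f-D(z,\cdot)$ is constant for some $z\in\X$ (in the second case, add the set $\{x\}$). We may assume that the variation $V(t)$ of $f\circ\gamma$ on $[0,t]$ is finite for every $t$. Fix $\lambda>0$ and reparametrize $\gamma$ by $\lambda t+V(t)$. The new curve, still denoted by $\gamma$, is $\alpha$-H\"older, and $f\circ\gamma$ is $1$-Lipschitz. Since $\lambda$ is arbitrary, it is enough to prove that this curve is $1$-Lipschitz.

Let $F$ be the closed set of all times that have no neighborhood on which $\gamma$ is $1$-Lipschitz, and suppose that $F\neq\varnothing$. By Baire's theorem, there are a relatively open interval $J$ that meets $F$ and a point $z\in\X$ such that $f-D(z,\cdot)$ is constant on $\gamma(J\cap F)$. The continuous function $D(z,\gamma(\cdot))$ is then $1$-Lipschitz on $J\cap F$ and on each component of $J\setminus F$, hence on $J$. By the first part of the proof, $\gamma$ is $1$-Lipschitz on $J$, which is a contradiction.
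\end{proof}

\begin{theorem}\label{rigidity}
Almost surely, the following holds. Let $d$ be a geodesic metric on $\bm$ that induces the topology of $\bm$ and satisfies $d(x_*,\cdot)=D(x_*,\cdot)$. Assume one of the following two conditions:
\begin{itemize}
\item[\rm(i)] $D\leq C\,d^\alpha$, for some $\alpha>1/2$ and $C<\infty$;
\item[\rm(ii)] $d\leq D$, and every $d$-ball of radius $r$ has volume at most $Cr^\beta$, for some $\beta>3$ and $C<\infty$.
\end{itemize}
Then $d=D$.
\end{theorem}

\begin{proof}
Note that $Z$ is $1$-Lipschitz for $d$. Assume (i). Every $d$-geodesic is $\alpha$-H\"older for $D$, so Theorem \ref{length} gives $D\leq d$. In particular, a $d$-geodesic that ends at $x_*$ is a $D$-geodesic. By (G4), we get $d(\bp(s),\bp(t))\leq D^\circ(s,t)$ for almost all $s,t$, and then for all $s,t$ by continuity. The maximality of $D$ yields $d\leq D$.

Assume (ii), and let $\ve=d(x,y)$ be small. By Proposition \ref{strip}, a $d$-geodesic from $x$ to $y$ contains the centers of at least $\ve^\delta(D(x,y)/\ve)^2$ disjoint open $D$-balls of radius $\ve/2$. These balls are contained in the $d$-ball of radius $2\ve$ centered at $x$. By (P3), we get $D(x,y)^2\leq C'\ve^{\beta-2-2\delta}$. Taking $\delta$ small gives (i).
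\end{proof}

We now turn to the free Brownian disk $\mathbb D$ pointed at a uniform boundary point. In \cite{View}, this space is constructed from a five-dimensional Bessel bridge and a forest of trees with nonnegative labels, and the label $\Lambda_x$ of $x\in\mathbb D$ is its distance from the distinguished boundary point.

\begin{corollary}\label{disk}
Almost surely, the length of any curve $\gamma$ in $\mathbb D\setminus\partial\mathbb D$ which is H\"older continuous with exponent larger than $1/2$ is the total variation of $t\mapsto\Lambda_{\gamma(t)}$.
\end{corollary}

\begin{proof}
Under $\N_0(\cdot\mid\min Z<-1)$, remove from $\bm$ the closed ball of radius $1$ centered at $x_*$, and let $U$ be the connected component that contains $\bp(0)$. By \cite{Stars}, the completion of $U$ for its intrinsic metric is, conditionally on its perimeter, a free Brownian disk pointed at an interior point, and its interior is $U$. The intrinsic metric agrees locally with $D$. So the last assertion of Theorem \ref{length} holds in the interior of this disk. This property is scale invariant and does not involve the distinguished point. For a given perimeter, the laws of the two kinds of pointed disks become equivalent when the distinguished point is forgotten \cite[Section 6]{View}. Hence the property holds for $\mathbb D$, and we apply it to the distance-like function $\Lambda$.
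\end{proof}

\rem The boundary of the open set $U$ in this proof is a nonconstant curve of $\bm$ along which $Z$ is constant. When parametrized by boundary length, it is H\"older continuous with any exponent smaller than $1/2$ \cite[Section 3]{GMglue}. So the exponent $1/2$ in Theorem \ref{length} cannot be lowered. We do not treat the case $\alpha=1/2$, nor curves of $\mathbb D$ that touch the boundary.

\section{The invariance principle}
\label{sec:inv}

Let $\mu$ be an offspring distribution with mean $1$ and variance $\sigma_\mu^2>0$, which has a finite exponential moment. Let $\nu$ be a centered probability measure on $\R$ with variance $\sigma_\nu^2>0$, which has a finite moment of some order $q>8$. We let $T_n$ be a Galton--Watson plane tree with offspring distribution $\mu$, conditioned to have $n$ vertices (we only consider values of $n$ for which this makes sense). Given $T_n$, its edges are assigned independent variables with law $\nu$. The label $\ell(v)$ of a vertex $v$ is the integer part of the sum of these variables along the ancestral line of $v$.

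Add a vertex $v_*$ with label $\min\ell-1$. For every corner of $T_n$, draw an edge from this corner to the next corner, in cyclic contour order, that has a strictly smaller label, or to $v_*$ if there is no such corner. These edges can be drawn without crossings, and they form a planar map $\MM_n$. The length of an edge is the absolute difference of the labels of its endpoints, which is a positive integer. We write $d_{\MM_n}$ for the resulting distance on the vertex set $V(\MM_n)$. If $\nu$ is supported on $\{-1,0,1\}$, then $\MM_n$ is a quadrangulation and $d_{\MM_n}$ is its graph distance. We set
$$a_n:=\frac1{\sigma_\nu}\Big(\frac{\sigma_\mu}{2}\Big)^{1/2}n^{-1/4}.$$

\begin{theorem}\label{invariance}
The space $(V(\MM_n),a_n\,d_{\MM_n})$, equipped with the uniform probability measure, converges in distribution to $(\bm,D,\Vol)$ as $n\to\infty$, in the Gromov--Hausdorff--Prokhorov sense.
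\end{theorem}

In order to use Theorem \ref{criterion}, we need a strong approximation of the labeled tree. Let $v_0,\ldots,v_{n-1}$ be the vertices of $T_n$ in lexicographical order. The \L ukasiewicz path $(X_k)_{0\leq k\leq n}$ starts from $0$, and $X_{k+1}-X_k+1$ is the number of children of $v_k$. In this section, $L$ denotes a quantity of the form $(\log n)^C$, where the constant $C$ may change from one occurrence to the next.

\begin{proposition}\label{coupling}
One can couple $(T_n,\ell)$ with $(\be,Z)$ in such a way that, with probability tending to $1$,
$$\max_{k\leq n}|X_k-\sigma_\mu\sqrt n\,\be_{k/n}|\leq L\qquad\hbox{and}\qquad\max_{k<n}|a_n\ell(v_k)-Z_{k/n}|\leq L\,n^{\frac1q-\frac14}.$$
\end{proposition}

Under this coupling, heights in the two trees differ by fluctuations of order $n^{1/4}$. Running the same Brownian motion along corresponding branches would thus create errors of order $n^{1/8}$ on labels, which are just too large. The following lemma avoids this loss.

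\begin{lemma}\label{time-change}
Let $m\leq n$ and $1\leq A\leq n$. Let $s_0=0,s_1,\ldots,s_m$ be nonnegative reals such that $|s_k-s_j-(k-j)|\leq A\sqrt{k-j}$ whenever $j<k$. One can couple two linear Brownian motions $B$ and $B'$ so that $\max_{k\leq m}|B(s_k)-B'(k)|=O(A\log^2n)$, outside an event of probability $O(n^{-2})$. The implicit constants are universal.
\end{lemma}

\begin{proof}
Extend the sequence $(s_k)$ with unit increments. Set $w:=\lceil4A^2\rceil$, and let $m'$ be the smallest number of the form $2^rw$, $r\geq0$, which is at least $m$. If $j<k$ are multiples of $w$, then $s_k-s_j$ is within a factor $2$ of $k-j$. We construct $B(s_k)$ and $B'(k)$, for multiples $k\leq m'$ of $w$, by L\'evy's midpoint method, using the same independent standard Gaussian variables for both processes. We start with $B(s_{m'})=\sqrt{s_{m'}}\,\xi$ and $B'(m')=\sqrt{m'}\,\xi$. If $i$ is the midpoint of a dyadic subinterval $[j,k]$ of $[0,m']$, we set
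$$B(s_i)=(1-\vartheta)B(s_j)+\vartheta B(s_k)+\sqrt{\vartheta(1-\vartheta)(s_k-s_j)}\ \xi_i,\qquad B'(i)=\frac{B'(j)+B'(k)}2+\frac{\sqrt{k-j}}2\,\xi_i,$$
where $\vartheta=(s_i-s_j)/(s_k-s_j)=\frac12+O(A/\sqrt{k-j})$. We complete both processes independently. Outside an event of probability $O(n^{-2})$, all the Gaussian variables used above, and all normalized increments of $B$ between the times $s_k$ and of $B'$ between integer times, are bounded by $\log n$. The two coefficients of $\xi_i$ differ by $O(A)$. So the maximal error grows by $O(A\log n)$ at each of the $O(\log n)$ levels. Passing from multiples of $w$ to all integers adds another $O(A\log n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coupling}]
{\it Step 1.} Let $S$ be a random walk with step distribution $\mu(\cdot+1)$. By \cite{KMT}, we can couple $S$ with a Brownian motion $W$ with variance $\sigma_\mu^2$ so that $\max_{k\leq n}|S_k-W_k|\leq\log^2n$ outside an event of probability $O(n^{-2})$. Set $m:=\lfloor\log^6n\rfloor$. Up to time $n-m$, conditioning on $S_n=-1$, resp.\ on $W_n=0$, amounts to using the density $F(S_{n-m})$, resp.\ $G(W_{n-m})$, where
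$$F(x)=\frac{\P(S_m=-1-x)}{\P(S_n=-1)},\qquad G(x)=\sqrt{\frac nm}\,\exp\Big(-\frac{x^2}{2\sigma_\mu^2m}\Big).$$
Under the law with density $G(W_{n-m})\leq\sqrt n$, the coupling bound still holds with probability tending to $1$, and $W_{n-m}/\sqrt m$ is tight. The local limit theorem then shows that $F(S_{n-m})/G(W_{n-m})\to1$ in probability under this law. So the total variation distance between the two weighted laws of the pair $(S,W)$ tends to $0$. During the last $m$ steps, both bridges are bounded by $L$ with probability tending to $1$. Hence the two bridges can be coupled within distance $L$, with probability tending to $1$.

Shifting the bridges cyclically at their first minimum gives $X$ and $\sigma_\mu\sqrt n\,\be_{\cdot/n}$, by the cyclic lemma and Vervaat's theorem \cite{Ver}. The classical lower envelope of the three-dimensional Bessel process shows that $\min(\be_s,\be_{1-s})\geq c\sqrt s/\log^2(1/s)$ for $s\leq1/2$, with a random $c>0$. So the two times of the minimum are within cyclic distance $L$ with probability tending to $1$. L\'evy's modulus of continuity then gives the first bound of the proposition.

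\smallskip
{\it Step 2.} Write $d_T$ for the graph distance on $T_n$. If $v_j$ is an ancestor of $v_k$, then $X_k-X_j$ is the sum of the first $d_T(v_j,v_k)$ increments of the weak ascending ladder height process of the walk reversed at time $k$. For the unconditioned walk, these increments are independent with law $\mu((i,\infty))$, $i\geq0$, which has mean $\sigma_\mu^2/2$ (compare \cite{MM03}). We apply Bernstein's inequality, noting that the conditioning event has probability of order $n^{-3/2}$. With probability tending to $1$, all degrees are at most $L$, and all such pairs satisfy
$$\Big|X_k-X_j-\frac{\sigma_\mu^2}2\,d_T(v_j,v_k)\Big|\leq L\sqrt{d_T(v_j,v_k)}.$$
For arbitrary $j<k$, if $v_i$ is the last common ancestor of $v_j$ and $v_k$, then $\min_{[j,k]}X-X_i$ lies between $0$ and the degree of $v_i$. Equip $\T$ with the distance $\Delta:=2\sigma_\mu^{-1}\sqrt n\,d_\be$, and set $\psi(v_k):=p(k/n)$. Using Step 1, we get, with probability tending to $1$,
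\begin{equation}\label{quasi}
|\Delta(\psi(u),\psi(v))-d_T(u,v)|\leq L\sqrt{d_T(u,v)}\qquad\hbox{for all }u,v\in T_n.
\end{equation}
We now condition on $(T_n,\be)$ and assume \eqref{quasi}. We write $[\![x,y]\!]$ for segments in $\T$, and ``close'' means within $\Delta$-distance $L$.

If $w$ lies on the path from $u$ to $v$ in $T_n$, then $\psi(w)$ is close to $[\![\psi(u),\psi(v)]\!]$. Indeed, let $x$ be the projection of $\psi(w)$ on this segment. Since images of neighbors are close, the paths from $w$ to $u$ and from $w$ to $v$ contain respective vertices $u'$ and $v'$ whose images are close to $x$. By \eqref{quasi}, $d_T(w,u')\leq d_T(u',v')\leq L$, and so $\psi(w)$ is close to $x$.

\smallskip
{\it Step 3.} We use the heavy path decomposition \cite{ST}. For every vertex that is not a leaf, select a child with a maximal number of descendants. The edges of $T_n$ are partitioned into paths $P_1,P_2,\ldots$, each of which starts with an edge from the root or an edge to an unselected child, and then follows selected children up to a leaf $e_i$. Each ancestral line uses at most $1+\log_2n$ of these paths. We list them by nondecreasing height of their starting point, and we let $e_0$ be the root.

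Let $\T_i$ be the subtree of $\T$ spanned by $\psi(e_0),\ldots,\psi(e_i)$. Let $b_i$ be the projection of $\psi(e_i)$ on $\T_{i-1}$, and set $\Gamma_i:=[\![b_i,\psi(e_i)]\!]$. The segments $\Gamma_i$ have disjoint interiors, and $\Gamma_i$ is the intersection of the segments $[\![\psi(e_j),\psi(e_i)]\!]$, $j<i$.

Fix $i$, and write $u_0,\ldots,u_m$ for the vertices of $P_i$. Since $u_0$ lies between $e_i$ and $e_j$ for every $j<i$, the point $\psi(u_0)$ is close to each of the preceding segments. In an $\R$-tree, the distance to a nonempty intersection of finitely many closed subtrees is the maximum of the distances to these subtrees. So $\psi(u_0)$ is close to $\Gamma_i$. It is also close to $\T_{i-1}$, because $u_0$ lies between $e_0$ and some $e_j$ with $j<i$. Therefore it is close to $b_i$. It follows that every $\psi(u_k)$ is close to a point of $\Gamma_i$, whose distance from $b_i$ we denote by $s_k$, with $s_0=0$. For $j<k$, $\psi(u_j)$ is close to $[\![\psi(u_0),\psi(u_k)]\!]$, so that $s_k-s_j$ differs from $\Delta(\psi(u_j),\psi(u_k))$ by at most $L$. By \eqref{quasi}, the assumption of Lemma \ref{time-change} holds with $A=L$.

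\smallskip
{\it Step 4.} Given $(T_n,\be)$, let $Z$ have its usual conditional law given $\be$. Then $Y:=Z/(a_n\sigma_\nu)$ is Brownian motion indexed by $(\T,\Delta)$. The increments of $Y$ along the segments $\Gamma_i$ define independent Brownian motions $B_i$, which we extend independently to all times. For each $i$, using independent extra randomness, we construct $B'_i$ from $B_i$ by Lemma \ref{time-change}. By Sakhanenko's theorem \cite{Sak}, we then construct from $B'_i$ a random walk $S^i$ with step distribution $\nu$ such that
$$\E\Big[\max_{k\leq|P_i|}|S^i_k-\sigma_\nu B'_i(k)|^q\Big]\leq C\,|P_i|,$$
where $|P_i|$ is the number of edges of $P_i$ and $C$ only depends on $\nu$ and $q$. We assign the steps of $S^i$ to the edges of $P_i$. The walks $S^i$ are independent, so the labels have the required law. Since $\sum_i|P_i|<n$, all the maxima in the last display are at most $n^{1/q}\log n$ with probability tending to $1$. Moreover, with probability tending to $1$, the increments of $Y$ over the $O(n)$ pairs of close points introduced in Step 3 are all bounded by $L$. We thus have, simultaneously for all paths $P_i=(u_0,\ldots,u_m)$ and all $k\leq m$,
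$$\big|S^i_k-\sigma_\nu(Y_{\psi(u_k)}-Y_{\psi(u_0)})\big|\leq L\,n^{1/q}.$$
Summing over the at most $1+\log_2n$ paths used by an ancestral line gives the second bound of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariance}]
We realize the couplings of Proposition \ref{coupling} with the same pair $(\be,Z)$ for all $n$. Every subsequence has a further subsequence along which, a.s., the bounds of this proposition hold for $n$ large. It is enough to prove almost sure convergence along the latter subsequence.

Since $q>8$, we can fix $a$ such that $\frac18<a<\frac14-\frac1q$, and then $b\in(\frac1{4a},2)$. We set $\eta_n:=n^{-a}$, so that $a_n\geq\eta_n^b$ for $n$ large. Let $G_n$ be the graph $\MM_n$ with edge lengths multiplied by $a_n$, and let $d_n=a_nd_{\MM_n}$. We set $\Psi_n(v_k):=\bp(k/n)$ and $\Psi_n(v_*):=x_*$, and we verify the assumptions of Theorem \ref{criterion}. All error terms below are uniform. We have $a_n\ell(v)=Z_{\Psi_n(v)}+o(\eta_n)$ and $d_{\MM_n}(u,v)\geq|\ell(u)-\ell(v)|$, which gives (ii).

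If $v_k$ is a child of $v_j$, then $X_j=\min_{[j,k]}X$ and $X_k-X_j\leq L$. So $d_\be(j/n,k/n)\leq L/\sqrt n$, and $D(j/n,k/n)=o(\eta_n)$ by \eqref{tree-holder}. In particular, if $\delta_n$ is one plus the maximal difference between labels of neighbors in $T_n$, we have $a_n\delta_n=o(\eta_n)$. For a corner $c$ of a vertex $v_j$, set $\tau(c):=k/n$, where $k$ is the largest index of a vertex seen by the contour up to the corner $c$. Again $X_j=\min_{[j,k]}X$ and $X_k-X_j\leq L$, so that
$$D(j/n,\tau(c))=o(\eta_n)\qquad\hbox{and}\qquad a_n\ell(c)=Z_{\tau(c)}+o(\eta_n).$$
Along the contour, $\tau$ increases from $0$ to $1-1/n$ by steps of size $0$ or $1/n$. Define $D^\circ_\ell(c,c')$ in the same way as $D^\circ$, from the cyclic sequence of labels of corners. It follows that
\begin{equation}\label{discrete-D0}
a_nD^\circ_\ell(c,c')=D^\circ(\tau(c),\tau(c'))+o(\eta_n).
\end{equation}
If $c$ and $c'$ are joined by an edge of $\MM_n$, then $D^\circ_\ell(c,c')\leq\delta_n$, so the images of the endpoints of this edge are at distance $o(\eta_n)$. The same is true for an edge incident to $v_*$, since $D(x_*,\cdot)=Z-\min Z$. All edges of $G_n$ have length at least $a_n$, and (i) follows.

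It remains to check the upper bound in (iii), for which we follow the argument of \cite{Topo}. Let $c,c'$ be two corners, and let $m$ be the minimal label on the arc from $c$ to $c'$. If we start from $c$ or from $c'$ and repeatedly follow the edge drawn from the current corner, we reach the first corner after $c'$ with label smaller than $m$, or $v_*$ if there is none. The label reached is at least $m-\delta_n$. So the distance in $\MM_n$ between the vertices of $c$ and $c'$ is at most $D^\circ_\ell(c,c')+2\delta_n$. By \eqref{discrete-D0}, the pseudo-metrics
$$\tilde d_n(s,t):=d_n(v_{\lfloor ns\rfloor},v_{\lfloor nt\rfloor}),\qquad s,t\in[0,1],$$
where $v_n:=v_0$, satisfy $\tilde d_n\leq D^\circ+o(1)$. They are thus relatively compact for uniform convergence, and any limit $\tilde d$ is a continuous pseudo-metric bounded above by $D^\circ$.

Let $s<t$ be such that $\be_s=\be_t$ and $\be>\be_s$ on $(s,t)$. By the first bound in Proposition \ref{coupling}, there are vertices of $T_n$ whose first and last corners $c_n,c'_n$ satisfy $\tau(c_n)\to s$ and $\tau(c'_n)\to t$. Since $c_n$ and $c'_n$ belong to the same vertex, the preceding bounds give $\tilde d(s,t)=0$. Local minima of $\be$ are distinct, so the triangle inequality extends this to all pairs with $d_\be(s,t)=0$. By the maximality of $D$, we have $\tilde d\leq D$. This proves (iii), since $v_*$ is at distance $a_n$ from a vertex of $T_n$.

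Theorem \ref{criterion} now shows that the correspondence formed by $(v_*,x_*)$ and the pairs $(v_{\lfloor ns\rfloor},\bp(s))$, $s\in[0,1]$, has distortion tending to $0$. Taking $s$ uniform gives a coupling of $\Vol$ with the uniform measure on $V(\MM_n)\setminus\{v_*\}$, which is supported on this correspondence. The Gromov--Hausdorff--Prokhorov convergence follows.
\end{proof}

\rem The condition $q>8$ is the translation of the condition $b<2$ in Theorem \ref{criterion}. We do not expect our moment assumptions to be optimal. The convergence of the labeled tree only requires $\nu(\{|x|>r\})=o(r^{-4})$ \cite{JM}, and we do not know whether Theorem \ref{invariance} holds under this weaker condition.

\end{document}
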